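\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\psl}{\widetilde{\mathrm{PSL}}_2(\mathbb{R})}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathbb{H}^2}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\mat}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Constant mean curvature tori]{Existence and classification of constant mean curvature tori in the Heisenberg group, $\h\times\R$ and $\psl$}
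\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homogeneous space $\E(\kappa,\tau)$ with $\kappa\leqslant0$ contains an immersed torus of constant mean curvature $H$ if and only if $4H^2+\kappa>0$. In particular the Heisenberg group contains such tori for every $H\neq0$. For each such $H$ there are families of tori of arbitrarily large dimension. We also prove that every constant mean curvature torus in these spaces is obtained from an explicit finite-dimensional system of ordinary differential equations. Both results rest on a representation formula in which the phase of the sister correspondence is the spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

We study compact constant mean curvature (CMC) surfaces in the homogeneous spaces $\E(\kappa,\tau)$ with $\kappa\leqslant0$ and $(\kappa,\tau)\neq(0,0)$. These spaces are the Heisenberg group $\nil$, the product $\h\times\R$ and $\psl$. The theory of their CMC surfaces is built on the Abresch--Rosenberg differential \cite{AR1,AR2} and on Daniel's sister correspondence \cite{dan}. When the mean curvature is critical, that is when $4H^2+\kappa=0$, there is also a harmonic Gauss map and a Weierstrass-type representation \cite{fermira1,dan2}. Daniel and Hauswirth \cite{DH} used it to obtain non-invariant annuli from an ODE and a period problem. Compact surfaces, however, occur only above the critical value.

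Our first result determines the mean curvatures of tori.

\begin{thmintro}[theorem \ref{main}]
The space $\E(\kappa,\tau)$ contains an immersed torus of constant mean curvature $H$ if and only if $4H^2+\kappa>0$. In that case, for every integer $d\geqslant1$, it contains a smooth $d$-parameter family of immersed tori of mean curvature $H$ in which each congruence class occurs only finitely many times.
\end{thmintro}

Thus tori exist for exactly the same values of $H$ as spheres. The construction of compact CMC surfaces of positive genus in these spaces, and of tori in particular, is one of the open problems in the ICM survey of Fern\'andez and Mira \cite[section 4.5]{icm}. For $\nil$ it is also the motivation of Berdinsky's paper \cite{ber}. We know of no published example. There are no rotational tori in these spaces, whereas for $\kappa>0$ many compact examples are known (see \cite[section 4.1]{icm} and \cite{MT}). The theorem shows that the assumptions on the genus in \cite{AR1,AR2}, and on stability in the recent uniqueness theorem of Espinar and Mira \cite{EM}, cannot be dropped for any value of $H$ at which spheres exist.

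In $\R^3$, tori were discovered by Wente \cite{wente} and made explicit by Abresch \cite{abresch}. Tori of large spectral genus, which can be deformed, are due to Ercolani, Kn\"orrer and Trubowitz \cite{EKT} and to Jaggy \cite{jaggy}.

Our second result describes all tori. It is the counterpart of the theorems of Pinkall and Sterling \cite{PS}, Hitchin \cite{hitchin} and Bobenko \cite{bobenko} for space forms.

\begin{thmintro}[see theorem \ref{classification}]
Every immersed CMC torus in $\E(\kappa,\tau)$ is of finite type. More precisely, for each $N\geqslant1$ there are two explicit commuting quadratic vector fields on $\R^{3N+4}$, and the CMC tori are exactly the surfaces given by those orbits which satisfy the degree condition of definition \ref{defpoly} and the closing conditions \eqref{closing}.
\end{thmintro}

The tool for both results is a family of flat connections. Berdinsky and Taimanov \cite{BT,ber} showed that CMC surfaces in $\nil$ lead to complex solutions of the sinh-Gordon equation, subject to a nonlinear reality constraint. Dorfmeister, Inoguchi and Kobayashi \cite{DIK} found that the corresponding associated family consists of surfaces in $\nil$ only in the minimal case, and developed a loop group method for that case. We instead let the ambient space vary with the spectral parameter, as it does along a family of sister surfaces. The immersion is then recovered from a $2\times2$ frame by a formula of Sym--Bobenko type (theorem \ref{representation}), in which the height is a sum of two difference quotients with respect to the spectral parameter. A related Lax pair for the sigma model on Berger spheres goes back to Cherednik \cite{cherednik}.

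With this formula at hand we can use ideas from the theory in space forms. The finite type argument follows the scheme of \cite{PS,BFPP}, and the description of periods by Abelian integrals follows \cite{hitchin,bobenko}. We solve the period problem near a limit in which all branch points of the spectral curve tend to $0$ or $\infty$; compare \cite{EKT,CKS}. In that limit the problem no longer depends on $(\kappa,\tau,H)$, and this is why we reach the whole range $4H^2+\kappa>0$. We make no claim about embedded surfaces, or about genus greater than one.

Section \ref{preliminaries} fixes the notation, and section \ref{secrep} contains the representation formula. The vector fields are introduced in section \ref{secpoly} and tori are classified in section \ref{secclass}. Periods are computed in section \ref{secperiod}. In section \ref{sectori} we construct the tori, using a lemma on hyperelliptic curves whose proof is deferred to section \ref{appendix}.

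\section{Preliminaries} \label{preliminaries}

\subsection{Surfaces in $\E(\kappa,\tau)$}

Throughout, $\kappa\leqslant0$ and $(\kappa,\tau)\neq(0,0)$. The space $\E(\kappa,\tau)$ is the set of $(w,x_3)\in\C\times\R$ with $1+\frac\kappa4|w|^2>0$, endowed with the metric
$$\frac{|\rmd w|^2}{(1+\frac\kappa4|w|^2)^2}+(\rmd x_3-\tau\chi)^2,\qquad
\chi=\frac{\im(\bar w\,\rmd w)}{1+\frac\kappa4|w|^2}.$$
The map $(w,x_3)\mapsto w$ is a Riemannian fibration over the plane of curvature $\kappa$, whose area form is $\frac12\rmd\chi$. The field $\xi=\partial/\partial x_3$ is a unit Killing field. Every direct isometry of the base lifts to an isometry preserving $\xi$. These lifts form the identity component of the isometry group, which has at most four components (see \cite[section 2.1]{icm}).

Let $X$ be an immersion of an oriented surface, with mean curvature function $H$. Let $\nu$ be the vertical component of its unit normal, $\Omega=\nu\,\rmd A$ the pull-back of the area form of the base, and $\eta=\langle\xi,\rmd X\rangle=\rmd x_3-\tau\chi$. Then
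\begin{equation} \label{eqeta}
\rmd\eta=-2\tau\Omega,\qquad \rmd{*\eta}=2H\Omega,
\end{equation}
where $*\rmd z=-i\,\rmd z$ in a conformal coordinate. The second identity holds because $\xi$ is a Killing field.

\begin{lemma} \label{necessary}
A compact immersed surface of constant mean curvature $H$ satisfies $4H^2+\kappa>0$ and $\nu\not\equiv0$.
\end{lemma}

\begin{proof}
The smallest solid cylinder $\{|w|\leqslant R\}$ containing the surface touches it. The mean curvature of its boundary is half the geodesic curvature of a circle, so it exceeds $\frac12\sqrt{-\kappa}$. This gives the inequality. If $\nu\equiv0$, then $\xi$ is tangent to the surface, which is impossible since its orbits are unbounded.
\end{proof}

\subsection{Normalization}

From now on we fix $H>0$ with $4H^2+\kappa>0$. After scaling the metric we have
$$H=\cos\theta,\qquad \tau=\sin\theta,\qquad |\theta|<\tfrac\pi2.$$
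The number $\gamma=1+\frac12(\kappa-4\tau^2)$ is less than $1$, and $\gamma+1=\frac12(4H^2+\kappa)>0$. Hence $\gamma=\cos2\sigma$ with $\sigma\in(0,\frac\pi2)$. We set $I=[-\sigma,\sigma]$.

The spectral parameter is $\zeta\in\C^*$. A function of $\zeta$ is also regarded as a function of $t\in\R$ through $\zeta=e^{it}$. We write $h^*(\zeta)=\overline{h(1/\bar\zeta)}$, so that $h^*=\bar h$ for real $t$. The degree of a Laurent polynomial is its highest exponent. Let
$$k=\frac\gamma2-\frac{\zeta^2+\zeta^{-2}}4=\sin(t-\sigma)\sin(t+\sigma).$$
Then $k(\theta)=\frac\kappa4$. Thus $\theta\in I$, with $\theta=\pm\sigma$ exactly for $\nil$. We have $k\leqslant0$ on $I$ and $k>0$ near $t=\frac\pi2$.

For $h\in C^1(I)$ we define
$$\ell(h)=\frac1{2\cos\sigma}\left(\frac{h(\sigma)-h(\theta)}{\sin(\sigma-\theta)}
+\frac{h(\theta)-h(-\sigma)}{\sin(\sigma+\theta)}\right),$$
where a quotient with vanishing denominator stands for $h'(\theta)$. The addition formulas give
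\begin{equation} \label{eqell}
\begin{gathered}
\ell(1)=0,\qquad \ell(\sin2t)=2\cos\theta,\\
\ell(kh)=h(\theta)\sin\theta,\qquad \ell(\sin(t-\theta))=\frac1{\cos\sigma}.
\end{gathered}
\end{equation}
(For $\theta=\pm\sigma$ these follow by continuity in $\theta$.)

\section{A representation formula} \label{secrep}

\begin{defn}
\emph{Data} on a domain of $\C$ are smooth complex functions $(p,r,c)$ such that
\begin{equation} \label{algebraic}
4c^2=p\bar r,\qquad (p,r)\neq(0,0)
\end{equation}
at every point and, with $n=|p|^2-|r|^2$,
\begin{equation} \label{system}
c_{\bar z}=-\frac i4n,\qquad p_{\bar z}=2i(cr+\gamma\bar cp),\qquad r_z=2i(\bar cp+\gamma cr).
\end{equation}
\end{defn}

The system \eqref{system} is elliptic, so data are real analytic. To any functions $(p,r,c)$ we associate the $1$-forms
\begin{align*}
\Theta&=\zeta p\,\rmd z+\zeta^{-1}r\,\rmd\bar z,&
\omega&=c(\zeta^2-\gamma)\rmd z+\bar c(\zeta^{-2}-\gamma)\rmd\bar z,\\
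\Theta^*&=\zeta\bar r\,\rmd z+\zeta^{-1}\bar p\,\rmd\bar z,&
\eta_t&=2i\zeta c\,\rmd z-2i\zeta^{-1}\bar c\,\rmd\bar z,
\end{align*}
and we set
$$\alpha=\mat(\omega,\Theta,\Theta^*),\qquad\text{where}\quad
\mat(a,B,C)=\begin{pmatrix}ia&B\\-kC&-ia\end{pmatrix}.$$
Let $D_\delta=\diag(e^{i\delta},e^{-i\delta})$ for $\delta\in\R$. Multiplying $p$ and $r$ by the constant $e^{2i\delta}$ sends data to data and $\alpha$ to $D_\delta\alpha D_\delta^{-1}$. We call this a \emph{change of phase}.

\begin{lemma} \label{flat}
Let $\Omega=\frac i2n\,\rmd z\wedge\rmd\bar z$. The first equation of \eqref{system} implies
$$\rmd\omega=-2k\Omega,\qquad \rmd\eta_t=-2\sin t\;\Omega,\qquad \rmd{*\eta_t}=2\cos t\;\Omega.$$
The three equations together imply $\rmd\alpha+\alpha\wedge\alpha=0$ for all $\zeta\in\C^*$.
\end{lemma}

\begin{proof}
The first three formulas follow by substituting $c_{\bar z}=-\frac i4n$. The first row of $\rmd\alpha+\alpha\wedge\alpha$, which determines the second, has entries $i\,\rmd\omega-k\Theta\wedge\Theta^*$ and $\rmd\Theta+2i\omega\wedge\Theta$. The first entry vanishes because $\Theta\wedge\Theta^*=-2i\Omega$. If $e_1$ and $e_2$ denote the left side minus the right side in the last two equations of \eqref{system}, then
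\begin{equation} \label{torsion}
\rmd\Theta+2i\omega\wedge\Theta=(\zeta^{-1}e_2-\zeta e_1)\,\rmd z\wedge\rmd\bar z.
\end{equation}
So the second entry vanishes too.
\end{proof}

For real $t$, the form $\alpha$ takes values in the Lie algebra of the group
$$G_t=\left\{\begin{pmatrix}u&v\\-k(t)\bar v&\bar u\end{pmatrix};\ |u|^2+k(t)|v|^2=1\right\}.$$
A \emph{frame} for data on a simply connected domain $U$ is a smooth map $F$ on $U\times I$ such that $F(z,t)\in G_t$ and $\rmd F=F\alpha$. Here and below, $\rmd$ acts on $z$ only. By lemma \ref{flat}, a frame exists and is determined by its values at one point of $U$. Let $(u,v)$ be its first row. Since $k\leqslant0$ on $I$ we have $|u|\geqslant1$, so we may set
$$w=v/\bar u,\qquad \varphi=\arg u,$$
with $\varphi$ smooth on $U\times I$. Then $1+k|w|^2=|u|^{-2}$, and the first row of the equation $F^{-1}\rmd F=\alpha$ reads
\begin{equation} \label{eqframe}
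\Theta=\bar u^2\rmd w,\qquad \omega=\rmd\varphi-k\chi_t,\qquad\text{where}\quad
\chi_t=\frac{\im(\bar w\,\rmd w)}{1+k|w|^2}.
\end{equation}

\begin{thm} \label{representation}
Let $U\subset\C$ be a simply connected domain.
\begin{itemize}
\item[1.] For any data on $U$ and any frame, the map
\begin{equation} \label{sym}
X(z)=\big(w(z,\theta),\ \ell(\varphi(z,\cdot))\big)
\end{equation}
is a conformal immersion into $\E(\kappa,\tau)$, with metric $(|p|+|r|)^2|\rmd z|^2$ and $\nu=\frac{|p|-|r|}{|p|+|r|}$. If $\nu\not\equiv0$, then $X$ has constant mean curvature $H$.
\item[2.] Up to a vertical translation, every conformal immersion of $U$ with mean curvature $H$ and $\nu\not\equiv0$ is of this form. Its data are unique up to a change of phase. Two such immersions have the same data, up to phase, if and only if they differ by an isometry in the identity component.
\end{itemize}
\end{thm}

\begin{proof}
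1. Write $2ic\,\rmd z=\vartheta_1+i\vartheta_2$ with real forms $\vartheta_j$, which do not depend on $t$. Then
$$\eta_t=2\cos t\;\vartheta_1-2\sin t\;\vartheta_2,\qquad \omega=\sin2t\;\vartheta_1-2k\vartheta_2.$$
By \eqref{eqframe}, $\rmd\varphi=\sin2t\;\vartheta_1+k(\chi_t-2\vartheta_2)$. Applying $\ell$ and using \eqref{eqell} we get
$$\rmd x_3=2\cos\theta\;\vartheta_1+\sin\theta\,(\chi_\theta-2\vartheta_2)=\eta_\theta+\tau\chi_\theta.$$
Hence $\eta=\eta_\theta$, and the first fundamental form of $X$ is $|\Theta|^2+\eta_t^2$ at $t=\theta$. By \eqref{algebraic} this is $(|p|+|r|)^2|\rmd z|^2$. The area form of the base pulls back to $\frac i2\Theta\wedge\bar\Theta=\frac i2n\,\rmd z\wedge\rmd\bar z$, which gives $\nu$. Comparing \eqref{eqeta} with lemma \ref{flat}, we see that the mean curvature is $\cos\theta$ wherever $\nu\neq0$. By analyticity this set is dense if it is not empty.

2. Let $X=(w,x_3)$ be such an immersion. Until further notice all forms are taken at $t=\theta$. Define $c$ by $\eta=\eta_\theta$ and $n$ by $\Omega=\frac i2n\,\rmd z\wedge\rmd\bar z$. By \eqref{eqeta},
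$$\rmd(4ie^{i\theta}c\,\rmd z)=\rmd(\eta+i{*\eta})=2ie^{i\theta}\Omega,$$
that is, $c_{\bar z}=-\frac i4n$. Therefore $\rmd\omega=-2k\Omega=-k\,\rmd\chi$, and $\omega+k\chi=\rmd\varphi$ for a function $\varphi$ which is unique up to a constant. Put $u=e^{i\varphi}(1+k|w|^2)^{-1/2}$ and $v=w\bar u$, and define $p,r$ by $\Theta=\bar u^2\rmd w$. Then $n=|p|^2-|r|^2$, and \eqref{algebraic} holds because $X$ is a conformal immersion.

The map $F_\theta:U\to G_\theta$ with first row $(u,v)$ satisfies $\rmd F_\theta=F_\theta\alpha$. So \eqref{torsion} vanishes at $\zeta=e^{i\theta}$, and $|e_1|=|e_2|$. Differentiating $p\bar r=4c^2$ with respect to $\bar z$ gives $\bar re_1+p\bar e_2=0$. Thus $e_1=e_2=0$ wherever $|p|\neq|r|$. This set is dense because $X$ is analytic, so $(p,r,c)$ are data. A frame extending $F_\theta$ gives an immersion with the same $w$ and the same $\eta$ as $X$, that is, a vertical translate of $X$.

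By \eqref{eqframe}, all the choices above were forced except for the constant in $\varphi$, which is a change of phase. Finally, the data determine $\eta$, and they determine $F_\theta$ up to left multiplication by $G_\theta$. This multiplication acts on $w$ as the group of direct isometries of the base. The last assertion follows.
\end{proof}

\begin{rem}
If $\theta$ is replaced by another $t\in I$, the same data give an immersion of mean curvature $\cos t$ into $\E(4k(t),\sin t)$. These are the sister surfaces of \cite{dan}.
\end{rem}

\section{Polynomial solutions} \label{secpoly}

For $W=\mat(a,B,C)$, the equation $\rmd W=[W,\alpha]$ reads
\begin{equation} \label{lax}
\rmd a=ik(B\Theta^*-C\Theta),\quad \rmd B=2i(a\Theta-B\omega),\quad \rmd C=-2i(a\Theta^*-C\omega).
\end{equation}
For $N\geqslant1$, let $\cV_N$ be the space of matrices $\Lambda=\mat(a,B,B^*)$ with $a=a^*$ and
\begin{align*}
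a&=a_{N+1}\zeta^{N+1}+a_{N-1}\zeta^{N-1}+\dots+a_{-N-1}\zeta^{-N-1},\\
B&=B_N\zeta^N+B_{N-2}\zeta^{N-2}+\dots+B_{-N}\zeta^{-N}.
\end{align*}
It has real dimension $3N+4$. To $\Lambda$ we attach
\begin{equation} \label{leading}
p=B_N,\qquad r=B_{-N},\qquad c=a_{N+1},
\end{equation}
the corresponding form $\alpha=\alpha_\Lambda$, and the even Laurent polynomial
$$P=\det\Lambda=a^2+kBB^*.$$

\begin{prop} \label{flows}
The equation $\rmd\Lambda=[\Lambda,\alpha_\Lambda]$ has a unique solution $\Lambda:\C\to\cV_N$ for every initial value $\Lambda(0)$, and $P$ does not depend on $z$. If $P$ has degree $2N$, then the functions \eqref{leading} are data.
\end{prop}

\begin{proof}
By \eqref{lax} the equation is
\begin{align*}
a_z&=ik\zeta(\bar rB-pB^*),& B_z&=2i\big(\zeta pa-c(\zeta^2-\gamma)B\big),\\
a_{\bar z}&=ik\zeta^{-1}(\bar pB-rB^*),& B_{\bar z}&=2i\big(\zeta^{-1}ra-\bar c(\zeta^{-2}-\gamma)B\big).
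\end{align*}
By \eqref{leading}, the terms of degree $\pm(N+3)$ in the first column and $\pm(N+2)$ in the second cancel. So the derivatives with respect to $\re z$ and $\im z$ define two quadratic vector fields $V_1,V_2$ on $\cV_N$, of the form $V_j\Lambda=[\Lambda,\alpha_j]$.

The coefficients of $\zeta^{N+1}$ in $a_{\bar z}$, of $\zeta^N$ in $B_{\bar z}$ and of $\zeta^{-N}$ in $B_z$ give exactly \eqref{system}. The computation of lemma \ref{flat} therefore yields $V_1\alpha_2-V_2\alpha_1+[\alpha_1,\alpha_2]=0$. By the Jacobi identity, $V_1$ and $V_2$ commute.

Both fields preserve $P$. On an interval around $t=\frac\pi2$ we have $k>0$, so $P$ bounds $|a|$ and $|B|$ there. Hence the level sets of the determinant in $\cV_N$ are compact, and the flows are complete.

The coefficient of $\zeta^{2N+2}$ in $P$ is $c^2-\frac14p\bar r$. If it vanishes and $p=r=0$, then $P$ has degree at most $2N-2$. So \eqref{algebraic} holds when $P$ has degree $2N$.
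\end{proof}

\begin{defn} \label{defpoly}
A \emph{polynomial solution of order $N$} is a solution $\Lambda:\C\to\cV_N$ of $\rmd\Lambda=[\Lambda,\alpha_\Lambda]$ whose determinant has degree $2N$.
\end{defn}

We now study arbitrary data on $\C$ near $\zeta=\infty$. Let $S=\diag(\zeta,1)$, and write $\tilde W=SWS^{-1}$ for any matrix $W$. Then $\tilde\alpha$ is even in $\zeta$ and
$$\tilde\alpha=\zeta^2\Phi\,\rmd z+\alpha_0+O(\zeta^{-2}),\qquad
\Phi=\begin{pmatrix}ic&p\\ \bar r/4&-ic\end{pmatrix},$$
$$\alpha_0=\begin{pmatrix}-i\gamma c&0\\-\gamma\bar r/2&i\gamma c\end{pmatrix}\rmd z
+\begin{pmatrix}-i\gamma\bar c&r\\ \bar p/4&i\gamma\bar c\end{pmatrix}\rmd\bar z.$$
For a polynomial solution we also have
\begin{equation} \label{asymptotic}
\tilde\Lambda=\zeta^{N+1}\Phi+O(\zeta^{N-1}).
\end{equation}
By \eqref{algebraic}, $\Phi$ is nilpotent and nowhere zero. So there is a smooth map $\psi:\C\to\C^2\setminus\{0\}$, unique up to sign, such that $\Phi=\det(\psi,\cdot)\,\psi$. We set
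$$Q=\det(\psi,\psi_z).$$
This function plays the role of the Hopf differential.

\begin{lemma} \label{formal}
For any data on $\C$ the following hold.
\begin{itemize}
\item[1.] The function $Q$ is holomorphic, and $\det(\psi,\psi_{\bar z})$ vanishes nowhere.
\item[2.] Suppose that $Q$ is a non-zero constant. Then there is a unique traceless formal series $Y$ in $\zeta^{-1}$ such that $\tilde Y$ is even, $\tilde Y=\Phi+O(\zeta^{-2})$, $\det Y=-Q\zeta^{-2}$ and $\rmd Y=[Y,\alpha]$.
\item[3.] If the data come from a solution $\Lambda:\C\to\cV_N$, then the coefficient of $\zeta^{2N}$ in $P$ is $-Q$. A polynomial solution is determined by its data and by $P$.
\end{itemize}
\end{lemma}

\begin{proof}
1. Complete $\psi$ to a smooth basis $g=(\psi,\psi')$ of determinant $1$. Then $g^{-1}\Phi g=E$, where $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The flat form $\mathsf b=g^{-1}\tilde\alpha g+g^{-1}\rmd g$ is even in $\zeta$ and
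$$\mathsf b=(\zeta^2E+\mathsf b')\,\rmd z+\mathsf b''\rmd\bar z+O(\zeta^{-2}).$$
The lower left entry of $\mathsf b'\rmd z+\mathsf b''\rmd\bar z$ is $\det(\psi,\rmd\psi)+\tr(\Phi\alpha_0)$, and by \eqref{algebraic}
$$\tr(\Phi\alpha_0)=\tfrac14\left(|p|^2+|r|^2+2\gamma|p||r|\right)\rmd\bar z.$$
This is nowhere zero since $\gamma>-1$. Flatness at order $\zeta^2$ says that $\mathsf b''$ is a multiple of $E$. Hence $\det(\psi,\psi_{\bar z})\neq0$. Moreover
$$S^{-1}\mathsf bS=L'\rmd z+L''\rmd\bar z,\qquad L'=\zeta Z_0+O(1),\quad L''=O(\zeta^{-1}),$$
where $Z_0=\left(\begin{smallmatrix}0&1\\Q&0\end{smallmatrix}\right)$. Flatness of this form at order $\zeta$ gives $Q_{\bar z}=0$.

2. Put $Z=\zeta S^{-1}g^{-1}\tilde YgS$. We need a traceless series $Z=Z_0+\sum_{j\geqslant1}Z_j\zeta^{-j}$ with $\tr Z^2=2Q$ such that
$$R'=Z_z-[Z,L']\qquad\text{and}\qquad R''=Z_{\bar z}-[Z,L'']$$
vanish. The traceless matrices are the direct sum of $\C Z_0$ and its orthogonal complement for the trace form, and $[\cdot,Z_0]$ is invertible on this complement. The condition $\tr Z^2=2Q$ determines the component of $Z_j$ along $Z_0$ from $Z_0,\dots,Z_{j-1}$. The condition that $R'$ be a scalar series times $Z_0$ determines the other component in the same way. This defines $Z$ uniquely.

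Since $\tr Z^2$ is constant, $\tr(ZR')=\tr(ZR'')=0$. The first equality gives $R'=0$. By flatness we then have $R''_z=[R'',L']$. So the leading coefficient of $R''$ commutes with $Z_0$ and is orthogonal to it. Hence $R''=0$. With $J=\diag(-1,1)$, uniqueness gives $Z(-\zeta)=-JZ(\zeta)J$. This means that $\tilde Y$ is even, and it follows that $\tilde Y=\Phi+O(\zeta^{-2})$.

3. Write $g^{-1}\tilde\Lambda g=\zeta^{N+1}(E+\zeta^{-2}W_1+\cdots)$. The $\rmd z$ part of the equation for $\Lambda$, at order $\zeta^{N+1}$, is $[E,\mathsf b'-W_1]=0$. So the lower left entry of $W_1$ is $Q$, and $P=-Q\zeta^{2N}+\cdots$. If $Q\neq0$, let $h=\zeta^{N+1}+\cdots$ be the formal square root of $-\zeta^2P/Q$. Then $\Lambda=hY$ by the uniqueness in part 2.
\end{proof}

\section{Classification of tori} \label{secclass}

\begin{thm} \label{classification}
Let $\Gamma\subset\C$ be a lattice. Up to isometries, the conformal immersions $\C/\Gamma\to\E(\kappa,\tau)$ of mean curvature $H$ are exactly the maps \eqref{sym} obtained from a polynomial solution $\Lambda$ and the frame with $F(0,\cdot)=\id$, $\varphi(0,\cdot)=0$, such that for every $T\in\Gamma$ there is $\delta\in\R$ with
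\begin{equation} \label{closing}
\Lambda(T)=D_\delta\Lambda(0)D_\delta^{-1},\qquad F(T,\theta)D_\delta=\pm\id,\qquad \ell(\varphi(T,\cdot))=0.
\end{equation}
\end{thm}

\begin{proof}
Assume \eqref{closing}. By uniqueness for the ODE we have $\Lambda(z+T)=D_\delta\Lambda(z)D_\delta^{-1}$, and then $F(z+T,\theta)D_\delta=\pm F(z,\theta)$. So $w(\cdot,\theta)$ and $c$ are $\Gamma$-periodic, and so is $\rmd x_3=\eta_\theta+\tau\chi_\theta$. The last condition says that $x_3(T)=x_3(0)$. Thus $X$ descends to $\C/\Gamma$. By compactness $\nu\not\equiv0$, so $X$ has mean curvature $H$.

Conversely, let $X:\C\to\E(\kappa,\tau)$ be a $\Gamma$-periodic conformal immersion of mean curvature $H$. By lemma \ref{necessary} and theorem \ref{representation} it has data $(p,r,c)$. Translation by $T\in\Gamma$ acts on them by a change of phase $e^{2i\delta}$, and $T\mapsto e^{2i\delta}$ is a character of $\Gamma$. We call $W$ \emph{equivariant} if $W(z+T)=D_\delta W(z)D_\delta^{-1}$ for all $T\in\Gamma$.

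\emph{Step 1: $Q$ is a non-zero constant.} We have $\psi(z+T)=\pm D_\delta\psi(z)$, so $Q$ is periodic and hence constant. If $Q=0$, then by lemma \ref{formal} the map $[\psi]:\C\to\mathbb{CP}^1$ is an antiholomorphic local diffeomorphism. The pull-back of the round metric then descends to $\C/\Gamma$, contradicting the Gauss--Bonnet formula.

So the series $Y$ of lemma \ref{formal} exists, and it is equivariant by uniqueness. Since $k$ is invertible as a formal series, $Y=\mat(a,B,C)$ with $a$ even, $B$ and $C$ odd, and
$$a=c+O(\zeta^{-2}),\qquad B=p\zeta^{-1}+O(\zeta^{-3}),\qquad C=\bar r\zeta^{-1}+O(\zeta^{-3}).$$

\emph{Step 2: truncation.} Let $\cD W=\rmd W-[W,\alpha]$. For $j\geqslant1$ let $Y_j$ be obtained from $\zeta^{2j}Y$ by keeping only the positive powers of $\zeta$ in each of its three components. Then $\cD Y_j=\cD(Y_j-\zeta^{2j}Y)$. In the formulas \eqref{lax}, the left side of this equality gives lower bounds for the exponents of $\zeta$ and the right side gives upper bounds. We obtain
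\begin{equation} \label{error}
\begin{split}
\cD Y_j=\mat\big(&u_1\zeta^2\rmd z+u_2\zeta^{-2}\rmd\bar z+\vartheta,\\
&u_3\zeta\,\rmd z+u_4\zeta^{-1}\rmd\bar z,\ \ u_5\zeta\,\rmd z+u_6\zeta^{-1}\rmd\bar z\big).
\end{split}
\end{equation}
Here $u_1,\dots,u_6$ are sections of flat line bundles over $\C/\Gamma$ which do not depend on $j$, and $\vartheta$ is a complex $1$-form on $\C/\Gamma$. None of them depends on $\zeta$.

Adding $\mat(f_j,0,0)$ to $Y_j$, where $f_j$ is a function on $\C/\Gamma$, preserves the shape \eqref{error} and adds $\rmd f_j$ to $\vartheta$. We choose $f_j$ so that $\rmd{*\vartheta}=0$, and we keep the notation $Y_j$.

\emph{Step 3: finiteness.} Since $\alpha$ is flat,
$$\rmd(\cD Y_j)+\alpha\wedge\cD Y_j+\cD Y_j\wedge\alpha=0.$$
Comparing powers of $\zeta$, this expresses
$$(u_1)_{\bar z},\ (u_2)_z,\ (u_3)_{\bar z},\ (u_4)_z,\ (u_5)_{\bar z},\ (u_6)_z,\ \rmd\vartheta$$
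linearly in $(u_1,\dots,u_6,\vartheta)$, with coefficients independent of $j$. Together with $\rmd{*\vartheta}=0$, this is a linear elliptic system on a compact surface. Its solution space has finite dimension. Hence there are $m\geqslant1$ and constants $s_j$ such that $W=Y_m+\sum_{j<m}s_jY_j$ satisfies $\cD W=0$.

Write $W=\mat(a,B,C)$ and $N=2m-1$. The components $a,B,C$ are polynomials in $\zeta$ of degrees at most $N+1,N,N$, and their coefficients in these degrees are $c,p,\bar r$. By \eqref{lax}, $\mat(a^*,C^*,B^*)$ is also annihilated by $\cD$, and its components contain no positive power of $\zeta$. Thus
$$\Lambda=\mat(a+a^*,\,B+C^*,\,C+B^*)$$
takes values in $\cV_N$, is equivariant, and satisfies \eqref{leading} and $\rmd\Lambda=[\Lambda,\alpha]$. Since $Q\neq0$, it is a polynomial solution by lemma \ref{formal}.

\emph{Step 4: closing.} After an isometry, $X$ is given by the frame with $F(0,\cdot)=\id$. The equality $X(T)=X(0)$ gives $v(T,\theta)=0$ and $\ell(\varphi(T,\cdot))=0$. At $t=\theta$, translation by $T$ preserves $\rmd w$ and multiplies $\Theta=\bar u^2\rmd w$ by $e^{2i\delta}$. So $u(T,\theta)=\pm e^{-i\delta}$, which completes \eqref{closing}.
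\end{proof}

\section{Periods} \label{secperiod}

In this section $N$ is even. We fix an even Laurent polynomial $P$ of degree $2N$, with leading coefficient $P_{2N}$, which has simple roots and is positive on the unit circle. The \emph{spectral curve} is $\{(\zeta,y)\in\C^*\times\C;\ y^2=P(\zeta)\}$. For real $t$ we take $y>0$.

\begin{defn}
A \emph{period function} is a function $q:\R\to\R$ such that
\begin{itemize}
\item $q(t+\pi)=-q(t)$,
\item $q'=b/y$, where $b=b^*$ is an odd Laurent polynomial of degree at most $N+1$,
\item $\cos q$ and $(\sin q)/y$ extend holomorphically to $\zeta\in\C^*$.
\end{itemize}
We then set $T_q=b_{N+1}/(iP_{2N})$.
\end{defn}

Let $\Lambda$ be a polynomial solution with determinant $P$. Write $\Lambda_0=\Lambda(0)=\mat(a,B,B^*)$ and assume that $a>0$ on $I$. For $t\in I$, let $F_0(t)\in G_t$ have first row
$$\sqrt{\frac{a+y}{2y}}\ \left(1,\ \frac{-iB}{a+y}\right).$$
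This row is a left eigenvector of $\Lambda_0$ with eigenvalue $iy$, so $F_0\Lambda_0F_0^{-1}=\diag(iy,-iy)$. We denote by $X_\Lambda=(w,x_3)$ the immersion \eqref{sym} given by the frame with $F(0,\cdot)=F_0$ and $\varphi(0,\cdot)=0$.

\begin{prop} \label{periods}
Let $q$ be a period function and $T=T_q$. Then $\Lambda(T)=D_\delta\Lambda_0D_\delta^{-1}$ for some $\delta\in\R$, and for all $z\in\C$
$$w(z+T)=e^{2iq(\theta)}w(z),\qquad x_3(z+T)=x_3(z)+\ell(q).$$
\end{prop}

\begin{proof}
Let $K(z,\zeta)$ solve $\rmd K=K\alpha$ with $K(0,\zeta)=\id$. It is holomorphic in $\zeta\in\C^*$, and $\Lambda=K^{-1}\Lambda_0K$. Set
$$M=\cos q\;\id+\frac{\sin q}y\Lambda_0,\qquad D=K(T)^{-1}M.$$
These matrices are holomorphic on $\C^*$ and lie in $G_t$ for real $t$. Moreover $\tilde M$ and $\tilde D$ are even in $\zeta$, because $\tilde\Lambda_0$ and $(\sin q)/y$ are odd. We claim that $D$ is constant.

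On $\ker(\Lambda_0-iy)$ the matrix $M$ acts as a scalar $\mu$, which is the continuation of $e^{iq}$ to the spectral curve. It satisfies $\rmd\mu/\mu=b\,\rmd\zeta/(\zeta y)$. As $\zeta\to\infty$ on either sheet, we have $y=\pm\sqrt{P_{2N}}\,\zeta^N(1+O(\zeta^{-2}))$. By the definition of $T$ it follows that
$$\mu=\exp\left(iTy\zeta^{1-N}+O(1)\right).$$

Let $e_0\in\ker(\tilde\Lambda_0-iy)$ and $e(s)=\tilde K(sT)^{-1}e_0$ for $s\in[0,1]$. Then $e(s)$ lies in $\ker(\tilde\Lambda(sT)-iy)$. By \eqref{asymptotic} we have $\tilde\alpha=\zeta^{1-N}\tilde\Lambda\,\rmd z+O(1)$, and so
$$e'(s)=\left(-iTy\zeta^{1-N}+O(1)\right)e(s).$$
Gronwall's lemma gives $|\tilde De_0|=|\mu e(1)|\leqslant C|e_0|$, with $C$ independent of $\zeta$ for $\zeta$ large. The two eigenprojections $\frac12(\id\pm\tilde\Lambda_0/(iy))$ are $O(\zeta)$. Hence $\tilde D=O(\zeta)$. Being even, $\tilde D$ is bounded at $\infty$.

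Let $(u,v)$ be the first row of $D$. The entries of $\tilde D$ are $u$, $\zeta v$, $-k\zeta^{-1}v^*$ and $u^*$. Their boundedness at $\infty$ shows that $u$ is bounded and that $v$ tends to $0$, both at $\zeta=\infty$ and at $\zeta=0$. So $u$ is constant and $v=0$. Thus $D=D_\delta$ for some $\delta$, which proves the claim.

Since $K(T)D_\delta=M$ commutes with $\Lambda_0$, we get $\Lambda(T)=D_\delta\Lambda_0D_\delta^{-1}$. By uniqueness for the ODE, $\alpha(z+T)=D_\delta\alpha(z)D_\delta^{-1}$, and so $K(z+T)D_\delta=MK(z)$. For the frame $F=F_0K$ this gives
$$F(z+T,t)=\diag(e^{iq(t)},e^{-iq(t)})\,F(z,t)\,D_\delta^{-1}.$$
Thus $w$ is multiplied by $e^{2iq}$, and $\varphi$ increases by $q$ plus a constant. Since $\ell(1)=0$, the proposition follows from \eqref{sym}.
\end{proof}

To obtain a torus it is therefore enough to find $P$ and two period functions $q_1,q_2$ such that
\begin{equation} \label{periodproblem}
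q_j(\theta)\in\pi\Z,\qquad \ell(q_j)=0,\qquad T_{q_1},T_{q_2}\text{ are independent over }\R.
\end{equation}
These conditions do not involve $\Lambda_0$.

\section{Construction of tori} \label{sectori}

\subsection{The limit problem}

Let $N\geqslant2$ be even. We consider polynomials $f(\lambda)$ of degree $N$ with simple roots and $f(0)=1$, and polynomials $\beta(\lambda)$ of degree at most $N/2$. We say that $\beta$ has \emph{real periods} if all periods of $\beta\,\rmd\lambda/\sqrt{\lambda f(\lambda)}$ are real. The following lemma is proved in section \ref{appendix}.

\begin{lemma} \label{curves}
For every even $N\geqslant2$ there are such an $f$ and two polynomials $\beta_1,\beta_2$ of degree $N/2$ with real periods, such that $\beta_1$ and $\beta_2$ have no common root, their leading coefficients are independent over $\R$, and $\beta_2(0)=0$.
\end{lemma}

Let $\pm x_1,\dots,\pm x_N$ be the roots of $f(x^2)$. We join them to $0$ by arcs which are disjoint away from $0$, radial near $0$, and exchanged by $x\mapsto-x$. Along these arcs we continue the odd function
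$$A_\beta(x)=\int_0^x\frac{\beta(s^2)}{\sqrt{f(s^2)}}\,\rmd s=\beta(0)x+O(x^3),$$
and we set $\Pi(\beta)=(A_\beta(x_1),\dots,A_\beta(x_N))$. If $\beta$ has real periods, then $\Pi(\beta)\in\R^N$. When $f$ varies we let the arcs vary continuously.

The next argument is of a kind familiar from Whitham deformations (see for instance \cite{CS}).

\begin{lemma} \label{nondegenerate}
Near a triple given by lemma \ref{curves}, the map
$$\Psi(f,\beta_1,\beta_2)=\big(\Pi(\beta_1),\Pi(\beta_2),\beta_1(0),\beta_2(0)\big)$$
is a local biholomorphism onto an open subset of $\C^{2N+2}$.
\end{lemma}

\begin{proof}
The source has dimension $N+2(\frac N2+1)=2N+2$. Let a dot denote the derivative along a vector in the kernel of $\rmd\Psi$, and put $C_j=\sqrt{f(x^2)}\,\dot A_{\beta_j}$.

Near $x_i$, the function $A_{\beta_j}$ is the sum of its value at $x_i$ and of $\sqrt{x-x_i}$ times a holomorphic function. The first term has zero variation. So $C_j$ is holomorphic near $x_i$, and
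\begin{equation} \label{atroots}
C_j(x_i)=-\dot x_i\,\beta_j(x_i^2).
\end{equation}
Since $C_j$ is odd, it is also holomorphic near $-x_i$. It is therefore entire. As $\dot A_{\beta_j}=O(x)$ at infinity, $C_j$ is a polynomial of degree at most $N+1$. It is divisible by $x^3$, because $\dot\beta_j(0)=0$.

The polynomial $C_1(x)\beta_2(x^2)-C_2(x)\beta_1(x^2)$ has degree at most $2N+1$. It vanishes to order $3$ at $0$, and by \eqref{atroots} at the $2N$ points $\pm x_i$. Hence it is zero. Now $\beta_1,\beta_2$ are coprime, and in particular $\beta_1(0)\neq0$. So $x^3\beta_1(x^2)$, which has degree $N+3$, divides $C_1$. Thus $C_1=0$, and then $C_2=0$. By \eqref{atroots} all $\dot x_i$ vanish, so $\dot f=0$. Finally $\dot A_{\beta_j}=0$ gives $\dot\beta_j=0$.
\end{proof}

\subsection{Solution of the period problem}

\begin{prop} \label{solution}
For every even $N\geqslant2$ there are Laurent polynomials $P$ as in section \ref{secperiod}, arbitrarily close to the constant $1$, which have period functions satisfying \eqref{periodproblem}.
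\end{prop}

\begin{proof}
By the last formula of \eqref{eqell}, the real linear map
$$\Xi:\C\to\R^2,\qquad \Xi(\omega_0)=(h(\theta),\ell(h)),\quad\text{where } h(t)=2\re(\omega_0e^{it}),$$
is an isomorphism. Take a triple from lemma \ref{curves}. For $|\varepsilon|=1$, replacing $f(\lambda)$ by $f(\varepsilon^2\lambda)$ and $\beta_j(\lambda)$ by $\varepsilon\beta_j(\varepsilon^2\lambda)$ preserves all its properties. So we may assume that $\Xi(\beta_1(0))=(h_0,0)$ with $h_0\neq0$.

For $f$ near the given polynomial, for any $\beta$ and for small $\rho>0$, set
$$P=f(\rho^2\zeta^2)\,\bar f(\rho^2\zeta^{-2}),\qquad
b=i\rho\zeta\,\beta(\rho^2\zeta^2)-i\rho\zeta^{-1}\bar\beta(\rho^2\zeta^{-2}),$$
where the bar conjugates the coefficients. Then $P$ is as in section \ref{secperiod}, and it tends to $1$ as $\rho\to0$. Let $q_\beta$ be the primitive of $b/y$ with $q_\beta(t+\pi)=-q_\beta(t)$. The function $q_\beta/\rho$ extends smoothly to $\rho=0$, where it equals $2\re(\beta(0)e^{it})$.

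In the variable $x=\rho\zeta$ we have
$$\rmd q_\beta=\frac{\beta(x^2)-\rho^2x^{-2}\bar\beta(\rho^4x^{-2})}
{\sqrt{f(x^2)}\,\sqrt{\bar f(\rho^4x^{-2})}}\,\rmd x.$$
Fix a small $r_0>0$. Then $q_\beta$ is the odd primitive of this form on the annulus $\rho^2/r_0\leqslant|x|\leqslant r_0$. We continue it along the arcs and set
$$\Pi_\rho(\beta)=(q_\beta(x_1),\dots,q_\beta(x_N)).$$
For $|x|=r_0$, the value $q_\beta(x)$ is half the integral of $\rmd q_\beta$ from $-x$ to $x$ along that circle. So only the region $|x|\geqslant r_0$ enters the definition of $\Pi_\rho$. Consequently $\Pi_\rho(\beta)$ is smooth in $(\rho,f,\beta)$ up to $\rho=0$, and $\Pi_0=\Pi$.

Consider the map $\Psi_\rho$, with values in $\C^{2N}\times\R^4$, which sends $(f,\beta_1,\beta_2)$ to
$$\left(\Pi_\rho(\beta_1),\ \Pi_\rho(\beta_2),\ \frac{q_{\beta_1}(\theta)}\rho,\ \frac{\ell(q_{\beta_1})}\rho,\ \frac{q_{\beta_2}(\theta)}\rho,\ \frac{\ell(q_{\beta_2})}\rho\right).$$
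The map $\Psi_0$ is $\Psi$ followed by $\Xi$ in the last two factors. By lemma \ref{nondegenerate} it is a local diffeomorphism at our triple, where its value lies in $\R^{2N}\times\{(h_0,0,0,0)\}$. For small $\rho$, the image under $\Psi_\rho$ of a given small neighbourhood of the triple therefore contains a fixed neighbourhood of that value. We choose $\rho$ with $\rho h_0\in\pi\Q$, and then $(f,\beta_1,\beta_2)$ with
$$\Psi_\rho(f,\beta_1,\beta_2)\in\pi\Q^{2N}\times\{(h_0,0,0,0)\}.$$
For a suitable integer $m\geqslant1$, the functions $q_j=mq_{\beta_j}$ satisfy
$$q_j(x_i)\in\pi\Z\quad(1\leqslant i\leqslant N),\qquad q_j|_{t=\theta}\in\pi\Z,\qquad \ell(q_j)=0.$$

It remains to see that $q_j$ is a period function. It is odd, and it is real on $|\zeta|=1$. So its continuation along the arcs and along their reflections in this circle takes values in $\pi\Z$ at all $4N$ roots of $P$. A loop which follows one of these arcs and turns around its endpoint replaces $(q_j,y)$ by $(2\pi l-q_j,-y)$ for some $l\in\Z$. It thus preserves $\cos q_j$ and $(\sin q_j)/y$. These loops and the unit circle generate the fundamental group of $\C^*\setminus P^{-1}(0)$, so both functions are single-valued. They are bounded near the roots of $P$, hence holomorphic on $\C^*$.

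Finally, $T_{q_1}$ and $T_{q_2}$ are the leading coefficients of $\beta_1$ and $\beta_2$ times a common non-zero factor. So they are independent over $\R$.
\end{proof}

\subsection{Families of tori}

We call two immersed tori \emph{congruent} if their lifts to $\C$ differ by an isometry of $\E(\kappa,\tau)$ and a diffeomorphism of $\C$. In particular a torus is congruent to each of its coverings.

\begin{thm} \label{main}
Let $\kappa\leqslant0$ and $(\kappa,\tau)\neq(0,0)$. The space $\E(\kappa,\tau)$ contains an immersed torus of constant mean curvature $H$ if and only if $4H^2+\kappa>0$. In that case, for every $d\geqslant1$, it contains a smooth $d$-parameter family of such tori in which each congruence class occurs only finitely many times.
\end{thm}

\begin{proof}
The condition is necessary by lemma \ref{necessary}. Assume that it holds. After a choice of orientation and of scale we are in the setting of the previous sections. Fix an even $N\geqslant d+2$, take $P,q_1,q_2$ from proposition \ref{solution} with $P$ close to $1$, and let $\Gamma=\Z T_{q_1}+\Z T_{q_2}$.

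\emph{Initial values.} Let $\cA$ be the set of odd Laurent polynomials $a=a^*$ of degree at most $N+1$ such that $a=\sqrt P$ at $t=\pm\sigma$. It is an affine space of real dimension $N$, and it contains elements close to $\cos t/\cos\sigma$. For $a\in\cA$, the even Laurent polynomial $P-a^2$ vanishes at the four simple roots of $k$. So $P-a^2=kR$, where $R=R^*$ is even and has degree at most $2N$. Since
$$1-\frac{\cos^2t}{\cos^2\sigma}=\frac k{\cos^2\sigma},$$
there is a non-empty open set $\cA_0\subset\cA$ on which $a>0$ on $I$ and $R$ is close to $1/\cos^2\sigma$.

By the Fej\'er--Riesz theorem, $R=BB^*$, where $\zeta^NB$ is a polynomial in $\zeta^2$ of degree at most $N$ with no root in the closed unit disk. This factor is unique up to a constant of modulus one. If we normalize it by $B_{-N}>0$, it depends smoothly on $R$, and so $\zeta^NB$ is close to $1/\cos\sigma$.

Let $\Lambda$ be the solution with $\Lambda(0)=\mat(a,B,B^*)\in\cV_N$. Its determinant is $P$, so it is a polynomial solution. At $z=0$ we have $|p|<|r|$. By theorem \ref{representation} and proposition \ref{periods}, $X_\Lambda$ is an immersion of $\C/\Gamma$ with mean curvature $H$. It depends smoothly on $a\in\cA_0$.

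\emph{Congruences.} Let $\mathcal L$ be the quotient of $\{\Lambda_0\in\cV_N;\ \det\Lambda_0=P\}$ by the changes of phase of $B$. Having no root in the closed disk is an open condition, so $\cA_0$ is identified with an open subset of $\mathcal L$. The flows of proposition \ref{flows} give an action of $\C$ on $\mathcal L$. By proposition \ref{periods}, the orbits which meet $\cA_0$ are compact.

Suppose that two of our immersions satisfy $X_{\Lambda'}=\iota\circ X_\Lambda\circ h$, where $h$ is a diffeomorphism and the isometry $\iota$ lies in the identity component. Then $h$ is conformal, and it preserves the orientation because $H\neq0$. So $h(z)=\varepsilon z+z_0$. By theorem \ref{representation}, up to a change of phase the data of $\Lambda'$ are $(\varepsilon p,\bar\varepsilon r,\varepsilon c)\circ h$. This multiplies $Q$ by $\varepsilon^2$. Both solutions have $Q=-P_{2N}$, so $\varepsilon=\pm1$. If $\varepsilon=1$, part 3 of lemma \ref{formal} shows that $\Lambda'(0)=\Lambda(z_0)$ in $\mathcal L$. The isometry group has at most four components. It follows that the points of $\cA_0$ which give a fixed congruence class lie on at most eight orbits.

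Take a point of $\cA_0$ at which the orbits have maximal dimension; this dimension is at most $2$. Through it we choose a small closed $d$-dimensional disk whose tangent spaces meet those of the orbits trivially. Each orbit is compact, so it meets the disk in a finite set. The tori parametrized by this disk form the required family.
\end{proof}

\section{Appendix: proof of lemma \ref{curves}} \label{appendix}

Let $g=N/2$. Let $f$ be a polynomial of degree $2g$ with simple non-zero roots; we do not yet ask that $f(0)=1$. The curve $Y^2=\lambda f(\lambda)$ has genus $g$. If $\deg\beta\leqslant g$, the form $\beta\,\rmd\lambda/Y$ has at most a double pole at infinity, with no residue. The holomorphic forms are those with $\deg\beta<g$, and the imaginary parts of their periods along a homology basis can be prescribed in exactly one way. Hence there are unique polynomials $\beta^1,\beta^2$ of degree $g$ with real periods and with leading coefficients $1$ and $i$. They depend continuously on $f$. Set
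$$\Delta(f)=\im\big(\overline{\beta^1(0)}\,\beta^2(0)\big).$$

\begin{lemma} \label{path}
For every $g\geqslant1$ there is a path of such polynomials $f$ along which $\beta^1$ and $\beta^2$ have no common root, and such that $\Delta$ has opposite signs at the two ends.
\end{lemma}

This implies lemma \ref{curves}. Indeed, at a zero of $\Delta$ on the path, some non-trivial real combination $\beta_2$ of $\beta^1$ and $\beta^2$ vanishes at $0$. We take for $\beta_1$ any independent real combination. Then we divide $f$ by $f(0)$, and both $\beta_j$ by $\sqrt{f(0)}$.

\begin{proof}[Proof of lemma \ref{path}]
We argue by induction on $g$.

\emph{The case $g=1$.} Take $f=1-2\mu\lambda+\lambda^2$ with $-1<\mu\leqslant0$. For $\lambda=e^{is}$ we have
$$\frac{\rmd\lambda}Y=\pm\frac{i\,\rmd s}{\sqrt{2\cos s-2\mu}}.$$
The roots of $f$ cut the unit circle into the arcs $\{\cos s>\mu\}$ and $\{\cos s<\mu\}$. These lift to cycles on which $\rmd\lambda/Y$ has non-zero periods, respectively imaginary and real. So the two cycles form a basis of the rational homology.

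Let $m_1$ and $m_2$ be the averages of $\cos s$ on the two arcs for the weight $|\cos s-\mu|^{-1/2}$. The averages of $\sin s$ vanish. Therefore
$$\beta^1=\lambda-m_1,\qquad \beta^2=i(\lambda-m_2),\qquad \Delta=m_1m_2.$$
Since $m_2<\mu<m_1$, there is no common root, and $\Delta<0$ for $\mu=0$. As $\mu\to-1$ the weight on the first arc concentrates at $s=\pm\pi$, because $(1+\cos s)^{-1/2}$ is not integrable. So $m_1\to-1$, and $\Delta>0$ for $\mu$ near $-1$.

\emph{From $g$ to $g+1$.} We open a node; for the general theory of this degeneration see \cite{GKN}. Take a path for the genus $g$. For a large $\lambda_0>0$ put
$$J(\beta)=\int_0^{\lambda_0}\frac{\beta\,\rmd\lambda}Y,$$
along an arc which avoids the roots of $f$ and follows the positive real axis outside a fixed disk. Let $Y_0$ be the value of $Y$ at its end. As $\lambda_0\to\infty$, both $\beta^2(\lambda_0)/\beta^1(\lambda_0)$ and $J(\beta^2)/J(\beta^1)$ tend to $i$, uniformly along the path. We fix $\lambda_0$ so large that, along the whole path, $f(\lambda_0)\neq0$ and
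\begin{equation} \label{generic}
\beta^2(\lambda_0)/\beta^1(\lambda_0)\notin\R,\qquad \big(\im J(\beta^1),\im J(\beta^2)\big)\neq(0,0).
\end{equation}

For small $s>0$ let $\hat f=((\lambda-\lambda_0)^2-s^2)f$ and $\hat Y^2=\lambda\hat f$, with $\hat Y\sim(\lambda-\lambda_0)Y$ away from $\lambda_0$. Every polynomial of degree at most $g+1$ can be written uniquely as
$$\hat\beta=(\lambda-\lambda_0)\beta+\frac{Y_0h}{\log(1/s)},\qquad \deg\beta\leqslant g,\quad h\in\C.$$
The rational homology of the new curve has a basis consisting of $2g$ cycles of the old curve which avoid $\lambda_0$, a fixed small circle around $\lambda_0$, and the cycle over the arc from $0$ to $\lambda_0-s$. As $s\to0$, the integrals of $\hat\beta\,\rmd\lambda/\hat Y$, regarded as linear forms in $(\beta,h)$, behave as follows.
\begin{itemize}
\item On the old cycles they tend to the periods of $\beta\,\rmd\lambda/Y$.
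\item On the circle, the contribution of $\beta$ is $O(s^2)$. So the integral multiplied by $\log(1/s)$ tends to $2\pi ih$.
\item On the arc, $\int\rmd\lambda/\hat Y=Y_0^{-1}\log s+O(1)$. So the integral tends to $J(\beta)-h$.
\end{itemize}
By compactness, these limits are uniform along the path.

The conditions that $\hat\beta$ have real periods and a prescribed leading coefficient form a square real linear system in $(\beta,h)$. Its limit says that $\beta$ has real periods and the same leading coefficient, and that $h=i\im J(\beta)$. The limit system is invertible, so the solutions converge. Thus
$$\hat\beta^j=(\lambda-\lambda_0)\big(\beta^j+o(1)\big)+\frac{Y_0\big(i\im J(\beta^j)+o(1)\big)}{\log(1/s)},\qquad j=1,2.$$
In particular $\Delta(\hat f)\to\lambda_0^2\Delta(f)$. For small $s$, $\Delta$ therefore has opposite signs at the ends of the new path.

Suppose that $\hat\beta^1$ and $\hat\beta^2$ have a common root for a sequence $s\to0$ and a convergent sequence of points of the path. Since $\beta^1$ and $\beta^2$ have no common root, these roots tend to $\lambda_0$. Eliminating $(\lambda-\lambda_0)\log(1/s)$ from the two equations and passing to the limit, we obtain
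$$\beta^1(\lambda_0)\im J(\beta^2)=\beta^2(\lambda_0)\im J(\beta^1).$$
This contradicts \eqref{generic}. Hence, for small $s$, the polynomials $\hat f$ form the required path.
\end{proof}

\end{document}
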